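\documentclass[10pt,letterpaper]{article}
\usepackage{fullpage,amsmath,amssymb,amsthm}
\numberwithin{equation}{subsection}
\newtheorem{mainthm}{Theorem}
\renewcommand{\themainthm}{\Alph{mainthm}}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{corollary}[equation]{Corollary}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Det}{Det}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\At}{At}
\DeclareMathOperator{\age}{age}
\DeclareMathOperator{\ev}{ev}
\newcommand{\cO}{\mathcal O}
\newcommand{\cL}{\mathcal L}
\newcommand{\cD}{\mathcal D}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cK}{\mathcal K}
\newcommand{\cF}{\mathcal F}
\newcommand{\cT}{\mathcal T}
\newcommand{\fP}{\mathfrak P}
\newcommand{\fC}{\mathfrak C}
\newcommand{\oI}{\overline I}

\begin{document}

\title{The Virasoro constraints are local on the space of orbifold stable maps}
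\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We show that the Virasoro constraints of Gromov--Witten theory hold before integration, as identities in the derived category of the moduli space of orbifold stable maps. The target is any smooth separated Deligne--Mumford stack. It need not be proper or have a Hodge decomposition. It follows that the constraints hold separately on every compact piece of the space of curves meeting given subvarieties, in every genus. We deduce a residue formula of Baum--Bott type for complete families of curves and a degeneration theorem for curves of positive genus on Fano threefolds.
\end{abstract}

\tableofcontents

\section{Introduction}

An enumerative application of Gromov--Witten theory usually combines two kinds of argument. In Wise's count of hyperelliptic plane curves \cite{W}, the space of orbifold stable maps to $[\Sym^2\mathbf P^2]$ is cut down by incidence conditions, the result is separated into open and closed pieces, and the contribution of each piece is found on that piece alone. The totals are then calculated from universal relations. In genus zero these relations already hold on the moduli space, because the WDVV equations are pulled back from $\overline M_{0,4}$.

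The Virasoro constraints of Eguchi, Hori, Xiong and Katz \cite{EHX}, which apply in every genus, seem to be of a different nature. Their coefficients depend on the Hodge types of the insertions, and their quadratic term is a weighted sum over dual bases of the cohomology of the target $X$. The usual statement therefore needs a compact K\"ahler target, and it concerns all the curves of a given degree at once. See \cite{P} for a discussion of this dependence on more than the symplectic structure.

We will show that the constraints are nevertheless local. The starting observation is that they only use the first index of $H^q(X,\Omega^p)$, and this index is a grading of \emph{sheaves}. Every term, including the quadratic one, can thus be written as a morphism to the dualizing complex $K_M$ of the derived moduli space $M$. We do this in Section~\ref{moduli}, where the following is stated precisely as Theorem~\ref{main}.

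\begin{mainthm}\label{A}
Let $X$ be a smooth separated Deligne--Mumford stack of finite type over $\mathbf C$, and let $M$ be a quasi-compact open substack of the derived moduli space of orbifold stable maps to $X$. For every $k\geq1$ and every choice of descendants, the $k$-th Virasoro expression
\[
\bigotimes_i\ev_i^*\Omega^{p_i}[p_i]\longrightarrow K_M
\]
is zero in the derived category of $M$.
\end{mainthm}

Such an identity can be evaluated on cohomology classes with supports and multiplied by any class in $H^*(M,\cO_M)$. This is done in Section~\ref{enum}.

\begin{mainthm}\label{B}
Suppose that the insertions are supported on closed subsets $V_i$. Then the Virasoro constraints hold separately on every proper connected component of the space of curves whose marked points lie on the $V_i$. They remain valid with an additional insertion from $H^*(M,\cO_M)$.
\end{mainthm}

For a single family of curves this is a residue theorem in the manner of Baum and Bott \cite{BB}. Suppose that $X$ has dimension $n$ and that $M$ is a proper component of the space of unmarked maps, of virtual dimension $d\geq 1$, with universal curve $C$. Then
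\[
\int_{[C]^{\rm vir}}\ \prod_{l=0}^{d}\Bigl(c_1(TX)+\bigl(l+\tfrac{3-n}2\bigr)c_1(\omega_{C/M})\Bigr)
\]
is a sum of local contributions from the nodes. In particular it vanishes if all of the curves are smooth. Corollary~\ref{pencil} makes the contributions explicit when $d=1$. Corollary~\ref{fano} uses the vanishing to force curves of positive genus on a Fano threefold to degenerate. These conclusions concern one component at a time, so the usual constraints do not give them.

The numerical constraints have a long history. They were proved for a point by Kontsevich \cite{Ko}, for curves by Okounkov and Pandharipande \cite{OP}, and in the semisimple case by Givental and Teleman \cite{Gi,Te}. Jiang and Tseng formulated them for orbifolds \cite{JT}, and orbifold curves are treated in \cite{HJK}. Proofs have recently been announced for complete intersections \cite{OAI} and for all smooth projective varieties \cite{Vir}. Integrating Theorem~\ref{A} over the whole moduli space returns these constraints, as we check in Section~\ref{global}. What we claim as new is the local statement and its consequences. We use none of the proofs just listed, and we have not compared our method with that of \cite{Vir}.

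The idea of the proof is to twist the deformation theory of a map by the line bundle $\cO(y-x)$, where $x$ and $y$ are infinitesimally close points of the source curve. We write down a canonical form in $x$ and $y$, take its residue at $y=x$, and apply the residue theorem in $x$. Its poles are at the marked points, at the nodes, and at the zeros of a universal vector field. They give the linear, quadratic, and dilaton terms, respectively.

Several ingredients are borrowed. Treating virtual integration as Berezin integration on a shifted tangent bundle is a familiar idea from field theory (see \cite{Co}). The twist is an algebraic version of bosonization, used in topological gravity by E.~and H.~Verlinde \cite{VV}. Its infinitesimal form appears in the work of Ben-Zvi and Biswas on theta functions \cite{BZB}. The use of the zeros of a vector field goes back to Bott's residue formula.

\section{Basic facts about virtual forms}

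We work over $\mathbf C$. Fiber products, pullbacks, pushforwards, and symmetric powers are derived.

\subsection{The Berezin integral}

For a perfect complex $F$, put
\[
A^m(F)=\Sym^m(F[1])=(\Lambda^mF)[m],\qquad A(F)=\bigoplus_mA^m(F),\qquad \Det F=(\det F)[\operatorname{rank}F].
\]
We call $m$ the weight.

\begin{lemma}\label{berezin}
Let $F'\to F\to F''$ be an exact triangle of perfect complexes, with $F''$ of rank $\rho$ and amplitude $[-1,0]$. There is a canonical $A(F')$-linear map
\[
I:A^{m+\rho}(F)\to A^m(F')\otimes\Det F''.
\]
It commutes with pullback and with pushout along a map $F'\to G'$. If $F''$ is an extension of two such complexes, then $I$ is the composite of the two corresponding maps. If $F''$ is a vector bundle, $I$ is the usual projection. If $F''=E[1]$ for a vector bundle $E$, its restriction to $A(F')$ is multiplication by the top exterior power of $E\to F'$.
\end{lemma}

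\begin{proof}
The algebra $R=\Sym((F''[1])^\vee)$ acts on $A(F)$ by contraction, and the action is $A(F')$-linear. Define $I$ to be the projection $A(F)\to A(F)\otimes_R\cO$. We must identify its target.

If $F''$ is a vector bundle, then $A(F'')$ is a free $R$-module on its top exterior power. If $F''=E[1]$, then $A(F)$ is locally obtained from $A(F')$ by adjoining even variables $y_j$ with $dy_j=\xi_j\in F'[1]$. The coinvariants are computed by adjoining odd variables $\eta_j$ and using the differential $\sum(\eta_j+\xi_j)\partial/\partial y_j$. After the substitution $\eta_j\mapsto\eta_j-\xi_j$ this is the polynomial de Rham complex.

In both cases the target is the free $A(F')$-module on $\Det F''$, placed in weight $\rho$, and $I$ is as described. In general $F''$ is locally an extension of two complexes of these kinds. Coinvariants can be taken in stages, so the target is free on its piece of lowest weight. That piece is multiplicative in exact triangles and is identified with $\Det F''$. The stated compatibilities are those of the tensor product.
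\end{proof}

Let $M$ be a quasi-smooth derived Deligne--Mumford stack of virtual dimension $d$. Write $A^m_M=A^m(\mathbf L_M)$. The dualizing complex is $K_M=\Det\mathbf L_M$, and the lemma gives $I:A^d_M\to K_M$. A line bundle has a first Chern class in $H^0(A_M^1)$, namely its Atiyah class.

If $h:M'\to M$ is proper and quasi-smooth of relative dimension $\rho$, Grothendieck duality (\cite{Lu}, Section~6.4) gives a trace $h_*\Det\mathbf L_h\to\cO_M$. With the lemma, this gives maps
\[
h_*A^{m+\rho}_{M'}\to A^m_M,\qquad h_*K_{M'}\to K_M,
\]
both denoted $h_*$. They commute with $I$, composition, and base change, and they satisfy the projection formula. Signs are normalized so that $h_*$ is the Gysin map when the stacks are smooth. For a proper closed subset $\Gamma\subset M$ we write $\Tr_\Gamma:H^0_\Gamma(M,K_M)\to\mathbf C$ for the trace.

\subsection{Comparison with the virtual class}

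The next proposition is needed only to interpret Theorem~\ref{A}, and not to prove it. By a projective orbifold we mean a smooth proper Deligne--Mumford quotient stack with projective coarse moduli space.

\begin{proposition}\label{compare}
Suppose that $M$ is proper, carries a vector bundle $V$ on which its stabilizers act faithfully, and carries a line bundle that descends to an ample bundle on the coarse moduli space. Let $\alpha\in H^0(A^d_M)$ be a product of first Chern classes and a class pulled back from the Hodge cohomology of a projective orbifold $Y$. Then
\[
\Tr_M I(\alpha)=\int_{[M]^{\rm vir}}\alpha .
\]
\end{proposition}

\begin{proof}
If $i$ is the inclusion of the derived zero locus of a section of a line bundle $L$, then $i_*1=c_1(L)$, by base change from $[\mathbf A^1/\mathbf G_m]$. So on both sides, passing to the zero locus amounts to multiplying $\alpha$ by $c_1(L)$. We call this the divisor formula. By base change again, both sides obey the projective bundle formula, and both are multiplied by the degree when $Y$ is replaced by a smooth finite flat cover. By \cite{KV} we may therefore assume that $Y$ is a projective variety.

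We use the argument of \cite{KV} once more for $M$. In the $N$-th fiber power of $\mathbf P(V\oplus\cO)$ over $M$, the points with non-trivial stabilizer have codimension at least $N$ in each fiber. For large $N$ they are missed by a general complete intersection of sufficiently ample divisors whose number is the relative dimension. Replacing $M$ by this intersection multiplies both sides by the same positive number. We may thus assume that $M$ is a projective derived scheme. Using the divisor formula, we may also assume that $\alpha\in H^d(Y,\Omega_Y^d)$.

Both sides are now functions of the cycle $[M\to Y]$. The derived bordism group of Lowrey and Sch\"urg is generated by such cycles, subject to the homotopy fiber, formal group law, and normal crossing relations. For the additive group law, each of these relations follows from the divisor formula and the additivity of $c_1$. Both functions therefore descend to that group. By the main theorem of \cite{LS}, it is isomorphic to the algebraic cobordism of $Y$, so it is generated by smooth projective varieties. On these the two sides agree.
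\end{proof}

The hypotheses hold for stable maps to a projective orbifold. The required bundles are direct images of sufficiently positive bundles on the universal curve, and their determinants (see \cite{AV,AGOT}). These are defined on the derived moduli space as well.

\section{Moduli of orbifold stable maps}\label{moduli}

We state the main theorem in Section~\ref{statement}. The remainder of this section reduces it to a calculation of residues, which is made in Section~\ref{calc}.

\subsection{Notation}

Let $X$ be a smooth separated Deligne--Mumford stack of finite type and dimension $n$, and let $\oI$ be its rigidified inertia stack. Let $M$ be a quasi-compact open substack of the space of orbifold stable maps \cite{AV,AGV}, with its derived structure as a mapping stack \cite{STV}. We assume, as we may, that the virtual dimension $d$ and the ages at the marked points are constant.

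We write $\pi:C\to M$ and $f:C\to X$ for the universal family, $\Sigma_i$ for the marked gerbes, and $\ev_i:M\to\oI$ for the evaluation maps. Put $\Sigma=\sum\Sigma_i$ and $\omega_{\log}=\omega(\Sigma)$, where $\omega$ is the relative dualizing sheaf. Let $\psi_i$ be the cotangent class of the coarse curve. The class $c_1(TX)$ is denoted $c$ on $C$, and $c_i$ at the $i$-th marked point.

Fix $k\geq1$, and define
\[
b=\frac{3-n}2,\qquad \sum_j[x]_j\,t^j=\prod_{l=0}^k(t+x+l),\qquad P(c,\psi)=\prod_{l=0}^k\bigl(c+(b+l)\psi\bigr).
\]
Put $\kappa=\pi_*P(c,c_1(\omega_{\log}))\in H^0(A_M^k)$.

Let $\nu:M^\partial\to M$ parameterize a node together with an ordering of its branches, and let $r$ be the order of the stabilizer of that node. Normalization maps $M^\partial$ to the space $M'$ of possibly disconnected stable maps with two more marked points, labeled $+$ and $-$. We have
\[
M^\partial\subset M'\times_{\oI\times\oI}\oI
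\]
as an open substack, where $\ev_-$ is understood to include inversion of the band (\cite{AGV}, Section~5). Thus $\mathbf L_{M^\partial}$ is the cone of $\ev_+^*-\ev_-^*:\ev_+^*\Omega_{\oI}\to\mathbf L_{M'}$. Introduce a variable $s$ and expand
\begin{equation}\label{delta}
\Lambda^{\rm top}(s^{-1}\ev_+^*-\ev_-^*)=\sum_p s^{-p}\delta_p .
\end{equation}
Define
\[
I_p:A^{d-1}_{M'}\big|_{M^\partial}\to K_{M^\partial},\qquad I_p(\alpha)=I(\delta_p\,\alpha).
\]
By Lemma~\ref{berezin}, the sum of the $I_p$ is the map $I$ of $M^\partial$. The individual $I_p$ are the local replacement for a sum over dual bases of Hodge degree $p$.

\subsection{The local constraint}\label{statement}

Choose non-negative integers $a_i$ and $p_i$ with $\sum(a_i+p_i)=d-k$. Put
\[
\cF=\bigotimes_i\ev_i^*\Omega_{\oI}^{p_i}[p_i],\qquad \mu_i=p_i+\age_i-\frac n2,\qquad \mu_+=p+\age_+-\frac n2 .
\]
Pulling back forms and multiplying by $\prod\psi_i^{a_i}$ defines $\tau:\cF\to A_M^{d-k}$. The same formula defines $\tau$ on $M'$.

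\begin{theorem}\label{main}
The following morphism $\cF\to K_M$ is zero in the derived category of $M$:
\begin{multline*}
\mathcal V_k=-I(\kappa\,\tau)+\sum_i\sum_{j=0}^k\bigl[a_i+\mu_i+\tfrac12\bigr]_j\,I\bigl(c_i^j\psi_i^{k-j}\tau\bigr)\\
+\frac12\,\nu_*\Bigl(r\sum_p\ \sum_{j+a_++a_-=k-1}(-1)^{a_-+1}\bigl[\mu_+-a_--\tfrac12\bigr]_j\,I_p\bigl(c_+^j\psi_+^{a_+}\psi_-^{a_-}\tau\bigr)\Bigr).
\end{multline*}
\end{theorem}

For example, if $X$ is a point and $M=\overline M_{0,4}$, the case $k=1$ reads $-\frac{15}4+4\cdot\frac34+3\cdot\frac14=0$.

\subsection{Curves with a line bundle}

Let $\fP$ be the smooth Artin stack of marked orbifold pre-stable curves with a line bundle $L$. Its universal curve $\pi:\fC\to\fP$ is also a smooth stack. The locus $Z\subset\fC$ of nodes has codimension $2$. Taking $L=f^*\det TX$ defines a map $M\to\fP$. Our cocycle calculations will all take place on $\fC$, with ordinary coherent sheaves.

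Let $T$ be the derived dual of $\Omega_\pi(\log\Sigma)$, and let $\At$ be the Atiyah extension of $T$ by $\cO$ associated to $L$. Then
\[
\mathbf L_\fP[1]=(\pi_*\At)^\vee .
\]
We choose the sign of this identification so that the first Chern class of a line bundle is the weight with which infinitesimal automorphisms act on its sections.

The zeroth cohomology sheaf $\At^{\log}$ of $\At$ is the rank $2$ bundle of first order operators on $L$ with symbol in $\omega_{\log}^{-1}$. The only other cohomology sheaf is in degree $1$. It is the line of smoothings of the node, supported on $Z$.

The tangent complex of $M$ is $\pi_*N$, where $N$ is the cone of $T\to f^*TX$. The differential of $M\to\fP$ is obtained by applying $\pi_*$ to the map
\begin{equation}\label{NtoAt}
N\to\At[1]
\end{equation}
induced by the differential of $\det TX:X\to B\mathbf G_m$.

\subsection{Twisting by a pair of points}

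Over $\fC$ the universal curve has a tautological point $x$. Let $C'\to\fC$ be the usual stabilization, in which a rational bubble appears when $x$ meets a marked point or a node. On $C'$, the point $x$ is always smooth, unmarked, and without stack structure. Its cotangent line is $\omega_{\log}$.

Let $Y\to\fC$ be the subscheme $(k+2)x$ of $C'$. Over $Y$ there is a second point $y$, and we put
\[
\cL=\cO(y-x).
\]

We will use the following coordinates near a marked point or node of order $r$. Choose a coordinate $u$ on an orbifold chart. At a node, choose $u$ and $v$ with $uv=q$, where $u$ is a coordinate on the branch $+$. Then $\zeta=(u/u(x))^r$ is a coordinate on $C'$ near $x$, with $\zeta(x)=1$. Put $s=\zeta(y)$. When a bubble forms, it meets the $u$-branch at $\zeta=\infty$, and it meets the marked point or the $v$-branch at $\zeta=0$. The function
\begin{equation}\label{frame}
e=\frac{\zeta-1}{\zeta-s}
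\end{equation}
generates $\cL$ along the whole bubble. Its values are $1$ at $\infty$ and $s^{-1}$ at $0$. In particular $\cL$ descends to the original curve, and cohomology can be computed on either curve.

Let $\cJ$ be the dual of the bundle of $(k+1)$-jets at $x$ of sections of $\At^{\log}\otimes\cL$ on $C'$. It maps to $\pi_*(\At^{\log}\otimes\cL)^\vee$. Define, on $Y$,
\[
\cD=\cJ\times_{\pi_*(\At^{\log}\otimes\cL)^\vee}\pi_*(\At\otimes\cL)^\vee .
\]
By duality for the nodal locus, $\cD$ is a sheaf, and there is an exact sequence
\begin{equation}\label{ext}
0\to\cT\to\cD\to\cJ\to0 .
\end{equation}
Locally $\cT$ has one summand $\cO\,t/(qt)$ for each node of the curve. Here $q$ is the smoothing parameter, and $t$ is the weight of the action on $q$, measured in a frame of $\cL$ at the node.

The elements $qt$ form a regular sequence in the polynomial ring on the $t$'s. Hence $\Sym^k\cD$ is an ordinary sheaf. Locally it is a sum of quotients of $\cO_Y$ by subsets of the $q$'s, so it has no non-zero sections supported over $Z\cup\Sigma$.

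Away from $Z$ we have $\At=\At^{\log}$ near $x$. Taking jets of sections of $\At\otimes\cL$ therefore splits \eqref{ext} there. We call this the \emph{canonical splitting}. It fails to extend over $Z$ in only one coordinate.

\begin{lemma}\label{jump}
Near a node, write sections of $\At^{\log}\otimes\cL$ as $e(\phi\,\zeta\partial_\zeta+\sigma)$. Use $\phi(x)$, $\sigma(x)$, and their iterated derivatives along $\zeta\partial_\zeta$ as a basis of $\cJ$, and measure $t$ in the frame $e$. There is a splitting of \eqref{ext} near $Z$ that agrees with the canonical splitting, except that on the branch $u=0$ it adds $rt$ to $\phi(x)$.
\end{lemma}

\begin{proof}
The part of the extension belonging to the other nodes is split by taking jets. For the given node, $\cJ$ is locally free and $qt=0$, so a splitting is the same thing as a splitting modulo $q$.

Over $q=0$, let $\widetilde\At$ be the zeroth cohomology sheaf of the restriction of $\At$. Its sections are triples $(\phi_+(u),\phi_-(v),\sigma)$, with no matching condition on $\phi_\pm$. The subsheaf $\At^{\log}$ is defined by the vanishing of
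\[
rt=\phi_+(0)-\phi_-(0).
\]
The sheaf $\cD/q\cD$ is the fiber product defining $\cD$, with $\widetilde\At$ in place of $\At$. Now
\[
(\phi_+,\phi_-,\sigma)\mapsto(\phi_+,\phi_-+rt,\sigma)
\]
is a local retraction onto $\At^{\log}$. Composing it with the jet map gives the desired splitting.
\end{proof}

\subsection{The twisted integral}

After base change to $M$, put $E_\cL=\pi_*(N\otimes\cL)^\vee$. This is an infinitesimal deformation of $\mathbf L_M$, so it has rank $d$ and amplitude $[-1,0]$. By \eqref{NtoAt} there is a map $\cD\to E_\cL[1]$.

The class $\psi_i$ and the differential of $\ev_i$ are both defined by restricting $N$ to $\Sigma_i$. On $C'$ the function $1$ trivializes $\cL$ along $\Sigma_i$. The definition of $\tau$ therefore also gives a map $\tau_\cL:\cF\to A^{d-k}(E_\cL)$.

For a vector bundle $W$, the inclusions $W\subset W(y)\supset W\otimes\cL$ on $C'$ give
\begin{equation}\label{det}
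\det\pi_*(W\otimes\cL)=\det\pi_*W\otimes\det W(y)|_y\otimes\det W(y)|_x^{-1}.
\end{equation}
Apply this to $f^*TX$ and $\omega_{\log}^{-1}$. The part of $N$ supported at the nodes contributes the line bundle of the boundary divisor, independently of $\cL$. We obtain
\[
\Det E_\cL\otimes\Theta\cong K_M,\qquad \Theta=\mathcal M|_y\otimes\mathcal M|_x^{-1},\qquad \mathcal M=L\otimes\omega_{\log}\bigl((n-1)y\bigr).
\]
The line bundle $\Theta$ is already defined on $Y$. Let $\cK$ be the pushforward to $\fC$ of
\[
\Sym^k\cD\otimes\Theta\otimes\omega_{Y/\fC}.
\]
We regard sections of $\omega_{Y/\fC}$ as principal parts of $1$-forms in $y$ with poles of order at most $k+2$ at $x$. On the universal curve $C$ of $M$ we now have a morphism
\[
B:\cK\otimes\pi^*\cF\to\pi^*K_M,\qquad B(G)=\Res_{y=x}I(G\,\tau_\cL).
\]
The simple poles form a subsheaf $\Sym^k\cD_0\subset\cK$, where $\cD_0=\cD|_{y=x}$. On this subsheaf, $B(G)=I(G\,\tau)$.

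Suppose that $G_\alpha$ are sections of $\omega\otimes\cK$, possibly with poles, on charts covering $\fC$, and that their differences are regular. The differences define a class in $H^1(\fC,\omega\otimes\cK)$. Pull it back to $C$, apply $B$, and take the trace along $\pi$. The result is a morphism
\[
\Res(G_\alpha):\cF\to K_M .
\]
We choose the sign so that a simple pole along a section contributes its usual residue.

\subsection{The dilaton term}

On each chart of $\fC$, choose frames $\ell_\alpha$ of $L$ and $\theta_\alpha$ of $\omega_{\log}$. Near a marked point or node we take $\theta_\alpha=d\zeta/\zeta$. Let $\gamma$ denote the value at $x$ of the symbol of a section of $\At^{\log}$. Let $\sigma_\alpha$ and $\chi_\alpha$ be the values at $x$ of the functions by which that section multiplies $\ell_\alpha$ and $\theta_\alpha$.

By Lemma~\ref{jump}, the canonical splitting makes $\sigma_\alpha$ and $\chi_\alpha$ regular sections of $\cD_0$. Multiplying a frame by a unit $g$ adds $\gamma(d\log g)$ to the corresponding section.

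\begin{proposition}\label{dilaton}
The expressions $P(\sigma_\alpha,\chi_\alpha)/\gamma$ have regular differences, and
\[
\Res\bigl(P(\sigma_\alpha,\chi_\alpha)/\gamma\bigr)=-I(\kappa\,\tau).
\]
\end{proposition}

\begin{proof}
The Kodaira--Spencer map $\Omega_\pi\to\pi^*\mathbf L_\fP[1]$ is evaluation of vector fields at $x$. It therefore factors through an injection $\gamma:\Omega_\pi\to\cD_0$. If $\cD'$ is the cokernel, we get a morphism of triangles
\[
\bigl(\cD_0[-1]\to\cD'[-1]\to\Omega_\pi\bigr)\longrightarrow\bigl(\pi^*\mathbf L_\fP\to\mathbf L_\fC\to\Omega_\pi\bigr).
\]
The $\sigma_\alpha$ and $\chi_\alpha$ glue to sections $\sigma$ and $\chi$ of $\cD'$. Away from $Z$ they are the weights of infinitesimal automorphisms fixing $x$, so they map to $c_1(L)$ and $c_1(\omega_{\log})$. The same is true on all of $\fC$. Indeed $H^1_Z(\mathbf L_\fC)=0$, because $\mathbf L_\fC$ has amplitude $[0,1]$ and $Z$ has codimension $2$.

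Lemma~\ref{berezin}, applied to the first triangle, gives
\[
I:\Sym^{k+1}\cD'\to\omega\otimes\Sym^k\cD_0[1].
\]
By naturality, the trace along $\pi$ of the image of $I(P(\sigma,\chi))$ is $\kappa$. It remains to describe $I$ by a cocycle.

Let $Q$ be the fiber of $\Sym^{k+1}\cD_0\to\Sym^{k+1}\cD'$, which lies in degrees $\leq0$. The restriction of $I$ to $\Sym\cD_0$ is linear and lowers the weight by $1$, so it is canonically zero. Thus $I$ is induced by a map of sheaves
\[
\mathcal H^0(Q)\to\omega\otimes\Sym^k\cD_0.
\]
Away from $Z\cup\Sigma$ this is division by $\gamma$, up to a universal sign. The target has no sections supported on $Z\cup\Sigma$. So division by $\gamma$ is regular on the whole ideal generated by $\gamma(\Omega_\pi)$, and $I(P(\sigma,\chi))$ is represented, up to that sign, by the differences in the statement.

To find the sign, replace $P$ by $\sigma$ and take $L=\cO(D)$ for a section $D=\{z=0\}$. With the frames $1$ and $1/z$, the expressions $\sigma_\alpha/\gamma$ are $0$ and $-dz/z$. Their residue is $-1$, whereas $\pi_*c_1(L)=1$.
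\end{proof}

\subsection{A canonical form}

Choose a coordinate $z$ on $C'$ near $x$ and a frame $\ell$ of $L$. Write sections of $\At^{\log}\otimes\cL$ as
\[
\frac{z-x}{z-y}\bigl(\gamma_0(z)\partial_z+\sigma_0(z)\bigr),
\]
and let $m=\ell\,dz/(z-y)^{n-1}$, a frame of $\mathcal M$. Put $N_k=(-1)^{k+1}(k+1)!$ and define
\begin{equation}\label{Phi}
\Phi=N_k\Bigl(\frac{\gamma_0(x)}{y-x}\Bigr)^{k}\Bigl(\frac{\gamma_0(x)}{\gamma_0(y)}\Bigr)^{b}\exp\Bigl(-\int_x^y\frac{\sigma_0\,dz}{\gamma_0}\Bigr)\frac{dx\,dy}{(y-x)^2}\otimes\frac{m(y)}{m(x)} .
\end{equation}
We expand in $y-x$ and keep the principal part. Its coefficients are homogeneous of degree $k$, and they are polynomials in the $(k+1)$-jets and in $\gamma_0(x)^{-1}$.

\begin{proposition}\label{canonical}
The form $\Phi$ does not depend on $z$ or $\ell$. The difference
\[
G_\alpha=\Phi-P(\sigma_\alpha,\chi_\alpha)/\gamma
\]
is polynomial in the jets.
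\end{proposition}

\begin{proof}
Replacing $\ell$ by $g\ell$ adds $\gamma_0g'/g$ to $\sigma_0$. This multiplies the exponential by $g(x)/g(y)$ and the last factor by $g(y)/g(x)$.

Now replace $z$ by $w(z)$, and put $D=(w(y)-w(x))/(y-x)$. The form $\sigma_0\,dz/\gamma_0$ is unchanged. The other quantities are multiplied as follows:
\[
\begin{array}{c|c|c|c}
\gamma_0(x)&\gamma_0(y)&dx\,dy/(y-x)^2&m(y)/m(x)\\ \hline
\vphantom{\Big|}D&w'(y)^2D^{-1}&w'(x)w'(y)D^{-2}&w'(y)^{2-n}w'(x)^{-1}D^{n-1}
\end{array}
\]
So $\gamma_0(x)/(y-x)$ is invariant. The factor with exponent $b$ is multiplied by $(D/w'(y))^{2b}$, and the last two factors together by $(w'(y)/D)^{3-n}$. These cancel because $2b=3-n$.

For the second claim, the coefficient of $(y-x)^{j-k-2}$ in $\Phi$ has a pole of order at most $j-k$ along $\gamma_0(x)=0$. Only $j\leq k+1$ occurs in the principal part. So the only pole in $\gamma_0(x)$ is simple, and it occurs in the coefficient of $(y-x)^{-1}$.

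To compute this pole we may take $\gamma_0=\gamma+\chi\cdot(z-x)$ and $\sigma_0=\sigma$, since any higher jet uses up more powers of $y-x$ than of $\gamma^{-1}$. The two middle factors of \eqref{Phi} then give
\[
\bigl(1+\chi(y-x)/\gamma\bigr)^{-b-\sigma/\chi}.
\]
By the binomial theorem, its coefficient of $(y-x)^{k+1}$ is $P(\sigma,\chi)/(N_k\gamma^{k+1})$. Finally, $\sigma$ and $\chi$ agree with $\sigma_\alpha$ and $\chi_\alpha$ modulo $\gamma$.
\end{proof}

By the canonical splitting, $G_\alpha$ is a section of $\omega_{\log}\otimes\cK$ away from $Z$. Since $\Phi$ is global, the differences of the $G_\alpha$ are the negatives of those in Proposition~\ref{dilaton}. We have proved the following.

\begin{corollary}\label{restheorem}
We have $\Res(G_\alpha)=I(\kappa\,\tau)$. As sections of $\omega\otimes\cK$, the $G_\alpha$ are singular only along $\Sigma$ and $Z$.
\end{corollary}

\section{Calculating the residues}\label{calc}

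We will show that the singularities of the $G_\alpha$ contribute the two remaining terms of $\mathcal V_k$.

\subsection{The form on a bubble}

Suppose that $x$ lies on a marked point or node, and use the coordinate $\zeta$. A section of $\At^{\log}\otimes\cL$ on the original curve restricts on the bubble to $e(\phi\,\zeta\partial_\zeta+\sigma)$, with $\phi$ and $\sigma$ constant. So we need only evaluate $G_\alpha$ on jets of this kind.

Let $\varepsilon$ be the frame of $\Theta$ defined by the frame $\ell\,(d\zeta/\zeta)/(\zeta-s)^{n-1}$ of $\mathcal M$. Then $m(y)/m(x)=s\varepsilon$. We also have $\gamma_0=\phi\zeta$. Substituting in \eqref{Phi} gives
\[
\Phi=N_k\,\phi^k\,s^{1-b-\sigma/\phi}\,\frac{ds}{(s-1)^{k+2}}\otimes\theta_\alpha\otimes\varepsilon .
\]
Here $\chi_\alpha=0$, so the term subtracted from $\Phi$ is the one containing $\sigma^{k+1}/\phi$. Thus $G_\alpha=G(\phi)\,\theta_\alpha\otimes\varepsilon$, where
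\begin{equation}\label{G}
G(\phi)=N_k\sum_{j=0}^k\phi^{k-j}\sigma^j\,\frac{(-\log s)^j}{j!}\,\frac{s^{1-b}\,ds}{(s-1)^{k+2}} .
\end{equation}
We will use the formula
\begin{equation}\label{binom}
N_k\Res_{s=1}\frac{(-\log s)^j}{j!}\,\frac{s^{-\lambda}\,ds}{(s-1)^{k+2}}=[\lambda]_j .
\end{equation}
It is the coefficient of $t^j$ in the identity $N_k\binom{-\lambda-t}{k+1}=\prod_{l=0}^k(t+\lambda+l)$.

\subsection{The determinant}

When $x$ is at a marked point or node there is a second identification of $\Det E_\cL$ with $K_M$, which we call the \emph{evident} one.

At a marked point, $e$ extends by $1$ to a global frame of $\cL$, so $E_\cL=\mathbf L_M$.

At a node, the function $1$ trivializes $\cL$ on the normalization. We trivialize the fiber of $\cL$ at the node by the function $1$ on the branch $-$, that is, by $se$. Then $\pi_*(N\otimes\cL)$ and $\pi_*N$ have filtrations with the same graded pieces. These are the tangent complex of $M'$, the shifted tangent space of $\oI$, and the line of smoothings of the node.

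\begin{lemma}\label{age}
The identification defined by $\varepsilon$ is $s^{-\age}$ times the evident one, where the age is taken on the $u$-branch.
\end{lemma}

\begin{proof}
It is enough to prove the corresponding statement about \eqref{det} for a vector bundle $W$. This is a statement on the smooth stack of curves with a vector bundle, so it can be checked in local frames.

On the bubble, $W$ is a sum of line bundles with frames $w$ on which the stabilizer acts by characters. If the age of $w$ is $a\in[0,1)$, the invariant sections near $\zeta=0$ are generated by $\zeta^aw$.

Filter the cohomology of $W$, $W(y)$, and $W\otimes\cL$ on $C'$ by the sections on the bubble that vanish at $\infty$. The remaining graded pieces are the cohomology of the rest of the curve and, for a node, the gluing condition at $\zeta=0$. They are the same for all three bundles, and they give the evident identification.

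The first piece is acyclic for $W$ and for $W\otimes\cL$. For $W(y)$ it has the basis $\zeta^aw/(\zeta-s)$. The evident identification is therefore obtained by comparing the fibers of $W(y)$ at $y$ and $x$ in this basis, whereas $\varepsilon$ uses the basis $w/(\zeta-s)$. They differ by $s^a$ for each $w$. Finally, $\omega_{\log}^{-1}$ has age $0$.
\end{proof}

\subsection{The marked points}

Along $\Sigma_i$ the form $\theta_\alpha$ has a simple pole with residue $1$. The contribution is therefore $B(G(\phi)\otimes\varepsilon)$.

Identify $E_\cL$ with $\mathbf L_M$ using $e$. Then $\phi$ becomes $\psi_i$ and $\sigma$ becomes $c_i$. The map $\tau_\cL$ was defined using the frame $1=se$ at $\Sigma_i$, and it has degree $a_i+p_i$ there. At the other marked points the two frames agree. Hence $\tau_\cL=s^{-a_i-p_i}\tau$.

Together with \eqref{G} and Lemma~\ref{age}, this makes the total exponent of $s$ equal to
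\[
1-b-a_i-p_i-\age_i=-\bigl(a_i+\mu_i+\tfrac12\bigr).
\]
By \eqref{binom}, the contribution of $\Sigma_i$ is
\[
\sum_{j=0}^k\bigl[a_i+\mu_i+\tfrac12\bigr]_j\,I\bigl(c_i^j\psi_i^{k-j}\tau\bigr).
\]

\subsection{The nodes}

Near $Z$, subtract from $G_\alpha$ the regular section obtained from the same polynomial by the splitting of Lemma~\ref{jump}. The difference is divisible by $t$ and is supported on the branch $u=0$. On that branch $\theta_\alpha$ has a simple pole at the node, with residue $-1$.

The principal part of $G_\alpha$ at $Z$ is therefore $t$ times a principal part on the curve over the boundary $q=0$. The latter has coefficients in $\Sym^{k-1}(\cD/q\cD)$, and it has a simple pole on one branch. At the node, the derivatives along $\zeta\partial_\zeta$ vanish on sections of $\widetilde\At$. Its residue is therefore represented by
\begin{equation}\label{quotient}
\frac{G(\phi_+)-G(\phi_-)}{t}\otimes\varepsilon ,
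\end{equation}
where $\phi_\pm$ now denote the values at the node.

We first explain what multiplication by $t$ does. Let $F$ be a perfect complex with a map $\cT\to F$. On the boundary, the relation $qt=0$ gives a map from the conormal line of the boundary, twisted by $\cL^{-1}$ and shifted by $1$, to the restriction of $F$. Call its cone $\overline F$. Lemma~\ref{berezin} and the trace give a Gysin map from $\Sym^{k-1}\overline F$ to $\Sym^kF$, which is natural in $F$.

For $F=\cD$ we have $\overline F=\cD/q\cD$. The Gysin map is linear over $\Sym\cD$. It takes $1$ to the first Chern class of the boundary divisor, which is $-t$ because $q$ has weight $t$. So it is multiplication by $-t$.

For $F=E_\cL[1]$, write $\overline F=E^\partial_\cL[1]$. By Lemma~\ref{berezin}, the Gysin map followed by the integral for $E_\cL$ is the integral for $E_\cL^\partial$ followed by pushforward from the boundary.

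The contribution of $Z$ is consequently obtained by integrating \eqref{quotient} with respect to $E^\partial_\cL$, taking the residue at $s=1$, and applying $-\frac12\nu_*$. The factor $\frac12$ accounts for the ordering of the branches. We now evaluate this, using throughout the frames of the evident identification.

By \eqref{frame}, $e$ is $1$ on the branch $+$ and $s^{-1}$ on the branch $-$. Since $\zeta\partial_\zeta$ has opposite weights on the two branches, we have
\[
\phi_+=\psi_+,\qquad \phi_-=-s\psi_-,\qquad \sigma=c_+ .
\]
In the frame $se$ at the node, $t=(\phi_+-\phi_-)/rs$. Hence
\begin{equation}\label{divided}
\frac{\phi_+^{k-j}-\phi_-^{k-j}}{t}=rs\sum_{a_++a_-=k-j-1}\psi_+^{a_+}(-s\psi_-)^{a_-}.
\end{equation}
In the same frame, sections $\xi_\pm$ of $f^*TX\otimes\cL$ on the two branches glue when $s^{-1}\xi_+=\xi_-$. So $E_\cL^\partial$ is the cone of
\[
s^{-1}\ev_+^*-\ev_-^*:\ev_+^*\Omega_{\oI}\to\mathbf L_{M'}.
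\]
The map $\tau_\cL$ and the classes $\psi_\pm$ and $c_+$ all come from $\mathbf L_{M'}$. On such classes the integral for $E_\cL^\partial$ is $\sum s^{-p}I_p$, by Lemma~\ref{berezin} and \eqref{delta}.

Collecting the powers of $s$ from this sum, \eqref{G}, \eqref{divided}, and Lemma~\ref{age}, we get the exponent
\[
-p+(1-b)+(1+a_-)-\age_+=-\bigl(\mu_+-a_--\tfrac12\bigr).
\]
By \eqref{binom}, the contribution of $Z$ is
\[
-\frac12\,\nu_*\Bigl(r\sum_p\sum_{j+a_++a_-=k-1}(-1)^{a_-}\bigl[\mu_+-a_--\tfrac12\bigr]_j\,I_p\bigl(c_+^j\psi_+^{a_+}\psi_-^{a_-}\tau\bigr)\Bigr).
\]
With the contributions of the marked points and Corollary~\ref{restheorem}, this proves Theorem~\ref{main}.\qed

\section{Local invariants and enumerative geometry}\label{enum}

\subsection{Curves meeting given subvarieties}

Let $V_i\subset\oI$ be closed subsets, and let $\Gamma$ be a proper, open and closed subset of $\bigcap\ev_i^{-1}(V_i)$. Choose
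\[
\gamma_i\in H^{q_i}_{V_i}(\oI,\Omega^{p_i}),\qquad \eta\in H^{q_0}(M,\cO_M),\qquad q_0+\sum q_i=\sum p_i .
\]
For instance, $\gamma_i$ could be the fundamental class of $V_i$ and $\eta$ could be $1$. Let $\gamma_\Gamma\in H^0_\Gamma(M,\cF)$ be the part of $\eta\prod\ev_i^*\gamma_i$ supported on $\Gamma$. Any morphism $\cF\to K_M$ can be applied to $\gamma_\Gamma$ and followed by $\Tr_\Gamma$. This defines the contribution of $\Gamma$ to each term of $\mathcal V_k$. Theorem~\ref{main} immediately gives the precise form of Theorem~\ref{B}.

\begin{corollary}\label{local}
$\Tr_\Gamma\mathcal V_k(\gamma_\Gamma)=0$.
\end{corollary}

Every term here depends only on a neighborhood of $\Gamma$ in $M$. For $X=[\Sym^2\mathbf P^2]$, we may take the $V_i$ at the ordinary marked points to be the loci of pairs containing given points. The corollary then applies to each connected component of the compactified space of hyperelliptic curves through those points.

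The class $\eta$ need not come from $X$. It may be pulled back from $H^*(\overline M_{g,m},\cO)$, whose non-zero classes of positive degree are not tautological.

\subsection{Complete families}

Suppose now that $X$ is a variety, that there are no marked points, and that $M$ is a proper connected component of the moduli space. Take $k=d$ and $\Gamma=M$. We abbreviate $c_1(\omega)$ to $\omega$.

First let $M$ be an unobstructed curve that meets the boundary transversally. At a node $z$ of one of the fibers, $M^\partial$ is a reduced point, so $d\ev_+-d\ev_-:TM'\to TX$ is an isomorphism there. Put
\[
\vartheta_z(t)=\det\bigl(e^{t/2}\,d\ev_+-e^{-t/2}\,d\ev_-\bigr).
\]

\begin{corollary}\label{pencil}
With each node weighted by the reciprocal of its number of automorphisms,
\[
\int_C\Bigl(c+\frac{3-n}2\omega\Bigr)\Bigl(c+\frac{5-n}2\omega\Bigr)=\sum_z\Bigl(\frac14-\frac{\vartheta_z''(0)}{\vartheta_z(0)}\Bigr).
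\]
\end{corollary}

\begin{proof}
We have $\vartheta_z(t)=\sum e^{(p-n/2)t}\delta_p$, and $I_p(1)=\delta_p/\vartheta_z(0)$ at $z$. For $k=1$, the coefficient of $I_p(1)$ in Theorem~\ref{main} is $\frac14-(p-\frac n2)^2$. The two orderings of the branches give the same residue.
\end{proof}

For example, let $X$ be a surface fibered in conics, with $\delta$ singular fibers. The left side is $-\frac14\omega^2=\frac14\delta$. On the right, $d\ev_+$ and $d\ev_-$ both have rank $1$, so each $\vartheta_z$ is constant and each node contributes $\frac14$.

When there are no nodes, the left side has to vanish, and this can contradict positivity.

\begin{corollary}\label{fano}
Let $X$ be a smooth Fano threefold, and let $M$ be a connected component of the space of non-constant unmarked stable maps of genus $g\geq1$. If $M$ has the expected dimension, then it contains a map with singular source.
\end{corollary}

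\begin{proof}
The virtual dimension $d$ is the anticanonical degree, so it is positive. The virtual class is the fundamental cycle. If all of the source curves were smooth, Theorem~\ref{main} and Proposition~\ref{compare} would give
\[
\int_{C}c\,(c+\omega)(c+2\omega)\cdots(c+d\,\omega)=0 .
\]
On the other hand, the map $C\to X\times M_{g,1}$ would have finite fibers. Indeed, by the rigidity lemma, a complete family of maps from a fixed curve is constant if the image of one point is fixed. The cotangent class is ample on every complete subvariety of $M_{g,1}$ \cite{Ke}. So $c+l\omega$ is ample on $C$ for all $l\geq1$. The class $c$ is nef, and it is positive on the fibers of $\pi$. The integral is therefore positive, which is a contradiction.
\end{proof}

\section{The numerical Virasoro constraints}\label{global}

We finish by checking that Theorem~\ref{main} refines the usual constraints. Let $X$ be a projective orbifold, let $M$ be the whole moduli space for a given genus, degree, and type of markings, and let $\gamma_i\in H^{q_i}(\oI,\Omega^{p_i})$. Apply Corollary~\ref{local} with $\Gamma=M$, and use Proposition~\ref{compare} to convert traces to Gromov--Witten invariants.

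\paragraph{The first two terms}

The universal curve is the moduli space with one more ordinary marked point \cite{AGV}, and $c_1(\omega_{\log})$ is the cotangent class at that point. Let $D_i$ be the pullback of the $i$-th section of the coarse curve. On $C$ we have
\[
\psi_i^{a}=\pi^*\psi_i^{a}+D_i\,\pi^*\psi_i^{a-1}\quad(a\geq1),\qquad P(c,c_1(\omega_{\log}))|_{D_i}=c_i^{k+1}.
\]
The first two terms of $\mathcal V_k$ therefore integrate to
\[
-\sum_{j=0}^{k+1}[b]_j\Bigl\langle\tau_{k+1-j}(c^j)\prod_i\tau_{a_i}(\gamma_i)\Bigr\rangle
+\sum_i\sum_{j=0}^{k+1}\bigl[a_i+\mu_i+\tfrac12\bigr]_j\bigl\langle\cdots\tau_{a_i+k-j}(c^j\gamma_i)\cdots\bigr\rangle ,
\]
where $\tau_a$ is the usual descendant notation and $\tau_{-1}=0$.

\paragraph{The quadratic term}

The map $M^\partial\to M'$ is a base change of the diagonal of $\oI$. It pushes $\delta_p$ forward to the part of the diagonal class lying in the cohomology of $\Omega^p\boxtimes\Omega^{\dim\oI-p}$. Moreover, $r$ times the diagonal class is $\sum\varphi_\lambda\otimes\varphi^\lambda$, for bases dual under the orbifold Poincar\'e pairing. Write $\mu_\lambda$ for the value of $p+\age-\frac n2$ on $\varphi_\lambda$. The last term of $\mathcal V_k$ integrates to
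\[
\frac12\sum_\lambda\sum_{j+a_++a_-=k-1}(-1)^{a_-+1}\bigl[\mu_\lambda-a_--\tfrac12\bigr]_j\Bigl\langle\tau_{a_+}(c^j\varphi_\lambda)\,\tau_{a_-}(\varphi^\lambda)\prod_i\tau_{a_i}(\gamma_i)\Bigr\rangle' .
\]
The prime denotes integration over $M'$, that is, the sum of the term of genus $g-1$ and all products of two invariants.

\paragraph{The unstable cases}

The two expressions above are the coefficients of the operator $L_k$ applied to the descendant potential (see \cite{Ge,JT}). Two degree zero coefficients remain, for which $M$ does not exist. In genus zero with two markings, the dilaton term is $-\int c^{k+1}\gamma_1\gamma_2$, and it cancels the term of $L_k$ that is quadratic in the primary variables. In genus one with no markings, the dilaton term vanishes, because it integrates a class of degree $k+1$ over a space of virtual dimension $1$.

Hence $L_k$ annihilates the potential for every $k\geq1$. The case $k=-1$ is the string equation, and the case $k=0$ follows by taking the commutator of $L_1$ and $L_{-1}$.

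\end{document}
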